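\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\fv}{\mathfrak v}

\title{Random walk on random walks: the critical window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a walker on $\Z$ whose drift is $\eps$ times a function of the local occupation number in a Poisson system of independent random walks. We take the density within $O(\eps)$ of a value at which the mean drift vanishes, so that the walker does not outrun the particles. As $\eps\to0$, on the time scale $\eps^{-4}$, its quenched and annealed laws converge to those of a non-Gaussian process: a diffusion in a Brownian potential that evolves by the additive stochastic heat equation. For monotone interactions we also find the speed to order $\eps^2$. Away from the critical density the second-order term is explicit, opposes the drift and has a jump at that density. Inside the window the rescaled speed converges to a nonlinear function, the speed of the limiting diffusion. The proofs combine a dyadic renormalization of the quenched transition operator with a sprinkling argument at the scale of the density fluctuations.
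\end{abstract}

\section{Introduction}

A particle in a disordered medium is often modelled by a random walk whose jump probabilities are themselves random. If the medium is one-dimensional and frozen, it contains traps that can make the speed vanish and the fluctuations non-Gaussian \cite{KKS,Sinai,Solomon}. If the medium evolves and mixes quickly, the traps dissolve and the classical limit theorems hold again \cite{AdHR,RV}. Conservative particle systems lie between these two cases, since a density fluctuation of width $\ell$ survives for a time of order $\ell^2$.

The basic example is the random walk on random walks, where the medium is a Poisson system of independent walks \cite{dHKS,HHSST}. Blondel, Hil\'ario, dos Santos, Sidoravicius and Teixeira \cite{BHSST} proved a law of large numbers and a central limit theorem for it at high density, in every dimension. Bethuelsen and V\"ollering \cite{BV} treated all densities in high dimension. On $\Z$, for nearest-neighbour walkers that distinguish occupied from empty sites, Hil\'ario, Kious and Teixeira \cite{HKT} obtained a central limit theorem outside an interval of densities, in whose interior the speed is zero. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} showed that this interval has at most one point. Both papers also cover the symmetric exclusion process; see further \cite{CP,HS}.

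These central limit theorems on $\Z$ hold because the walker leaves the particles behind. At the critical density it does not, and whether its fluctuations are then anomalous is a central question of the subject, raised for instance in \cite{HKT}. Simulations and heuristics point to anomalous behaviour \cite{AT,Huv,SB}. In particular, Huveneers \cite{Huv} predicts for a fast medium a crossover from a perturbative regime to a trapped one. The perturbative side is understood for exclusion processes: Avena, Franco, Jara and V\"ollering \cite{AFJV} found the hydrodynamic limit of a slow walker, and Jara and Menezes \cite{JM} proved that its fluctuations are the sum of a Brownian motion and another Gaussian process.

In this paper we reach the crossover scale itself, where the displacement caused by the medium is large enough to change which part of the medium the walker sees. We identify the scaling limit there and relate it to the long-time speed. To our knowledge this is the first non-Gaussian scaling limit for the model.

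\subsection{Definition of the model and main results}

Fix $\nu\in(0,1)$ and a density $\rho>0$. Place i.i.d.\ Poisson$(\rho)$ numbers of particles on the sites of $\Z$, and let them move independently in discrete time with step law $q(\pm1)=\nu/2$, $q(0)=1-\nu$. Let $N(x,t)$ be the number of particles at $x$ at time $t$. Given $b:\Z_+\to[-1,1]$ and $\eps\in(0,1/2]$, the walker $X$ starts at $0$. When it sees $k$ particles at its position, it steps by $\pm1$ with probability
\[
\alpha(k,\pm1)=\tfrac12\big(1\pm\eps b(k)\big).
\]
Its law given $N$ is called quenched. We write $\P^\rho$ and $\E^\rho$, or just $\P$ and $\E$, for the annealed law and expectation. Set
\begin{equation}\label{e:par}
\bar b(\rho)=\E^\rho\big[b(N(0,0))\big],\qquad \sigma(\rho)^2=\rho\,\bar b'(\rho)^2,\qquad m=\frac{\bar b(\rho)}{\eps}.
\end{equation}
The \emph{critical window} is the regime in which $m$ stays bounded as $\eps\to0$.

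Let $g_v$ be the centred Gaussian density of variance $v$, and let $\xi$ be the centred Gaussian random distribution on $\R^2$ with covariance
\[
\E\big[\xi(x,t)\xi(y,s)\big]=g_{\nu|t-s|}(x-y).
\]
It is the spatial derivative of the solution of the additive stochastic heat equation in equilibrium. At each fixed time it is a white noise. The limit process will be given by
\begin{equation}\label{e:sde}
dZ_t=\big(m_0+\sigma\xi(Z_t,t)\big)\,dt+dW_t,\qquad Z_0=0,
\end{equation}
where $W$ is an independent Brownian motion. To give \eqref{e:sde} a meaning, take a smooth, compactly supported probability density $\vartheta$ on $\R^2$ that is even in $x$, and put $\vartheta_\delta=\delta^{-2}\vartheta(\cdot/\delta)$. Let $\Q^\delta$ be the law, given $\xi$, of the solution of \eqref{e:sde} with $\xi*\vartheta_\delta$ in place of $\xi$. We view it as a random element of the space of probability measures on $C(\R_+)$, with the weak topology.

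\begin{theorem}\label{t:limit}
Let $\eps\to0$ and $\rho=\rho_\eps\to\rho_0\in(0,\infty)$ in such a way that $m\to m_0\in\R$. Put $\sigma=\sigma(\rho_0)$.
\begin{enumerate}
\item[(i)] (The limit process) As $\delta\to0$, $\Q^\delta$ converges in probability to a random law $\Q$ that does not depend on $\vartheta$. Let $Z$ have law $\Q$ given $\xi$.
\item[(ii)] (Scaling limit) The quenched law of the linearly interpolated path $(\eps^2X_{t/\eps^4})_{t\ge0}$ converges in distribution to $\Q$. In particular, this path converges to $Z$ under the annealed law.
\item[(iii)] (Non-Gaussianity) For every $\lambda\in\R$, as $t\to0$,
\[
\E\Big[e^{i\lambda(Z_t-m_0t)/\sqrt t}\Big]=e^{-\lambda^2/2}\bigg(1-\frac{\sigma^2\nu\lambda^2\sqrt t}{\sqrt{2\pi(1+\nu)^3}}\int_0^1\frac{1-r}{\sqrt r}\,e^{\frac{\lambda^2r}{2(1+\nu)}}\,dr\bigg)+o(\sqrt t).
\]
If $\sigma>0$, then $Z_t$ is not Gaussian for any sufficiently small $t>0$.
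\end{enumerate}
\end{theorem}

The function $b$ need not be monotone here. The same theorem holds for the symmetric exclusion process; see Remark~\ref{r:sep}.

In the second result time tends to infinity first, at fixed $\eps$. Let $\underline v$ and $\overline v$ be the lower and upper limits of $\E^\rho[X_t]/t$ as $t\to\infty$. Whenever a law of large numbers holds (see \cite{CKR,HKT}), both equal the speed.

\begin{theorem}\label{t:speed}
Assume that $b$ is non-decreasing and not constant. Let $\eps\to0$ and $\rho=\rho_\eps\to\rho_0\in(0,\infty)$, put $\sigma=\sigma(\rho_0)$, and let $v$ stand for either $\underline v$ or $\overline v$.
\begin{enumerate}
\item[(i)] (Outside the window) If $m\to\pm\infty$, then
\[
v=\eps\,\bar b(\rho)\mp\frac{\sigma^2}{1+\nu}\,\eps^2+o(\eps^2).
\]
\item[(ii)] (Inside the window) Suppose that $\bar b(\rho_0)=0$. There is an odd, non-decreasing function $\fv:\R\to\R$, depending only on $\sigma$ and $\nu$, with the following property. If $m\to m_0$ and $\fv$ is continuous at $m_0$, then
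\[
\lim_{\eps\to0}\frac{v}{\eps^2}=\fv(m_0)=\lim_{t\to\infty}\frac{\E[Z_t]}{t}.
\]
Moreover, $\fv(x)-x\to\mp\sigma^2/(1+\nu)$ as $x\to\pm\infty$.
\end{enumerate}
\end{theorem}

Part (i) applies at every fixed density with $\bar b(\rho)\ne0$. It says that the medium holds the walker back by an amount that does not shrink with the drift, so the coefficient of $\eps^2$ jumps at the zero of $\bar b$. This contrasts with media having a spectral gap, where the speed has a convergent perturbative expansion \cite{ABF}. By part (ii), the transition takes place in a window of densities of width $\eps$, where the response to the drift is nonlinear at leading order.

Setting $\nu=0$ in \eqref{e:sde} gives the Brox diffusion \cite{Brox} with drift. Its speed for $m_0\ge0$ is $(m_0-\sigma^2)_+$ \cite{KT}, and its approximation by walks in weak static disorder is due to Seignourel \cite{Sei}. Our results are the dynamic counterpart. The regime also resembles the intermediate disorder regime of directed polymers \cite{AKQ}.

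We do not settle the fluctuations at the critical density for fixed $\eps$ and $t\to\infty$. Nor do we determine the long-time fluctuations of $Z$, or prove the quadratic behaviour of $\fv$ at $0$ suggested by \cite{Huv}.

Section~\ref{s:con} collects the properties of the medium that we need. Section~\ref{s:ren} contains the renormalization. Theorems~\ref{t:limit} and~\ref{t:speed} are proved in Sections~\ref{s:lim} and~\ref{s:speed}, the latter using a decoupling proved in Appendix~\ref{s:dec}.

The density always lies in a fixed compact subset of $(0,\infty)$. Constants $c,C$ may depend on this set, on $b$ and $\nu$, and on exponents called $p$ and $\eta$. They do not depend on $\eps$. We write $f\lesssim g$ for $f\le Cg$, $\|\cdot\|_p$ for the norm of $L^p(\P)$, $|\cdot|_2$ for the $\ell^2$ norm and $\|\cdot\|_\infty$ for the supremum over $\Z$.

\subsection{Proof ideas}

Over a macroscopic time $\tau\ll1$ the medium perturbs the free walk by a relative amount $\tau^{1/4}$. The $k$-th term in the expansion of the quenched transition operator therefore moves the walker by about $\tau^{1/2+k/4}$. Since $1/\tau$ such intervals must be composed, the terms with $k\ge3$ are negligible, while the term $k=2$ is borderline. We estimate the first two terms by moment inequalities. The mean of the second is potentially log-divergent, and it is finite because the medium is symmetric. An induction over dyadic scales then controls the remainder, uniformly in the starting point. This uniformity lets us ignore the unknown law of the medium seen from the walker.

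Controlling an equation by finitely many iterated terms is the principle of rough path theory, and our induction is a version of the arguments of Davie \cite{Davie} and of Gubinelli and Tindel \cite{GT}. Diffusions with time-dependent distributional drift were constructed by such methods by Delarue and Diel \cite{DD} and by Cannizzaro and Chouk \cite{CC}. Theorem~\ref{t:limit}(i) is in the spirit of these works, although we obtain it directly from the lattice estimates.

To exchange the limits $t\to\infty$ and $\eps\to0$ we use multi-scale sprinkling, following \cite{BHSST,HHSST,HKT}. The decoupling of \cite{BHSST} changes the density by $t^{-1/16}$ after time $t$, which would take us out of the window. We need a change of order $t^{-1/4}$, with no logarithmic loss in $\eps$.

\section{Construction}\label{s:con}

As in \cite{BHSST}, we let the particles move for all $t\in\Z$, so that their trajectories form a Poisson process. The walker is driven by independent uniform variables attached to the space-time points: it steps right if the variable at its position is at most $\alpha(N,1)$. If $b$ is non-decreasing, two walkers of the same parity that use the same uniform variables stay ordered, provided the upper one sees at least as many particles at every point. In particular, $\E^\rho[X_t]$ is then non-decreasing in $\rho$.

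Throughout, we write
\[
n=\eps^{-2},\qquad \mu=\eps\bar b(\rho)=m/n,\qquad Y_t=n^{-1}\big(X_{n^2t}-\mu n^2t\big),
\]
and $\zeta(z,r)=b(N(z,r))-\bar b(\rho)$. Let $P$ be the transition operator of the walk with steps $\pm1$ and mean $\mu$, and let $\nabla h(x)=(h(x+1)-h(x-1))/2$. The quenched transition operator at time $r$ is then $P+\eps\zeta(\cdot,r)\nabla$. We use the standard bounds
\begin{equation}\label{e:hk}
|(\nabla^kP^r)(0,y)|\lesssim(1+r)^{-(k+1)/2}\,e^{-c(y-\mu r)^2/(1+r)},\qquad k=0,1,2,
\end{equation}
which are uniform in $|\mu|\le1/2$. They also hold, with $\mu=0$, for the $r$-step law $q_r$ of a particle and its nearest-neighbour differences. We also use the local central limit theorem for these kernels and their first differences; see \cite[Chapter 2]{LL}.

\begin{lemma}\label{l:cov}
For $j\ge0$ let $C_j(y)=\E[\zeta(0,0)\zeta(y,j)]$. Then $C_j$ is even and $0\le C_j\le q_j$. The field $\zeta-\bar b'(\rho)(N-\rho)$ has covariance $C_j-\sigma(\rho)^2q_j$, which lies between $0$ and $q_j^2$.
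\end{lemma}

\begin{proof}
The variables $N(0,0)$ and $N(y,j)$ share a Poisson$(\rho q_j(y))$ summand and are otherwise independent. Hence
\[
\E\big[(1+s)^{N(0,0)}e^{-\rho s}\,(1+t)^{N(y,j)}e^{-\rho t}\big]=e^{\rho q_j(y)st}.
\]
Comparing coefficients gives $C_j(y)=\sum_{k\ge1}c_k^2\,q_j(y)^k$, where the $c_k$ are the coefficients of $b$ in the orthonormal Charlier basis. The term of degree one in that expansion is $\bar b'(\rho)(N-\rho)$, and $\sum_{k\ge1}c_k^2\le1$.
\end{proof}

\begin{lemma}\label{l:mom}
For $p\ge2$, $r,r'\in\Z$ and finitely supported $f:\Z\to\R$, $F:\Z^2\to\R$,
\[
\Big\|\sum_zf(z)\zeta(z,r)\Big\|_p\lesssim|f|_2,\qquad \|S-\E S\|_p\lesssim|F|_2,
\]
where $S=\sum_{z,y}F(z,y)\zeta(z,r)\zeta(y,r')$.
\end{lemma}

\begin{proof}
The first bound holds because the $\zeta(z,r)$, $z\in\Z$, are independent, centred and bounded.

For the second, assume $j=r'-r\ge0$. The families $\omega_z$ of particles located at $z$ at time $r$ are independent. Let a superscript $[z]$ indicate that $\omega_z$ has been deleted. Put
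\[
G_z=\sum_yF(z,y)\zeta^{[z]}(y,r'),\qquad V_{z,y}=\sum_xF(x,y)\zeta^{[z]}(x,r).
\]
Deleting $\omega_z$ changes $\zeta(\cdot,r)$ only at $z$, and $\zeta(\cdot,r')$ only at the positions $y_i$, $i\le N(z,r)$, of the deleted particles. So the first bound gives $\|G_z\|_p\lesssim|F(z,\cdot)|_2$ and $\|V_{z,y}\|_p\lesssim|F(\cdot,y)|_2$. Also
\[
|S-S^{[z]}|\le2|G_z|+\sum_{i}\big(2|V_{z,y_i}|+4|F(z,y_i)|\big).
\]
The variables $G_z$ and $V_{z,y}$ do not depend on $\omega_z$. Writing $\E_z$ for the average over $\omega_z$, we obtain for $k\in\{2,p\}$
\[
\sum_z\big\|\E_z|S-S^{[z]}|^k\big\|_{p/k}\lesssim\sum_z\Big(|F(z,\cdot)|_2^k+\sum_yq_j(y-z)|F(\cdot,y)|_2^k\Big)\lesssim|F|_2^k.
\]
Now reveal the $\omega_z$ from left to right. The martingale increment of $S$ at step $z$ equals that of $S-S^{[z]}$. The case $k=2$ thus bounds the predictable quadratic variation in $L^{p/2}$, and the case $k=p$ bounds the sum of the $p$-th moments of the increments. The Burkholder--Rosenthal inequality \cite{Bur} finishes the proof.
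\end{proof}

For smooth, compactly supported $f$ on $\R^2$ define
\[
\xi_n(f)=n^{-5/2}\sum_{z,r}f(z/n,r/n^2)\,\zeta(z,r),
\]
and let $\xi_n'(f)$ be the same sum with an extra factor $(-1)^{z+r}$.

\begin{lemma}\label{l:clt}
If $\eps\to0$ and $\rho\to\rho_0$, then $\xi_n(f)\to\sigma(\rho_0)\xi(f)$ in distribution and $\xi_n'(f)\to0$ in $L^2$.
\end{lemma}

\begin{proof}
We have $\sum_yq_j(y)^2\lesssim(1+j)^{-1/2}$. By Lemma~\ref{l:cov}, replacing $\zeta$ by $\bar b'(\rho)(N-\rho)$ therefore changes either sum by a variable of variance $O(1/n)$.

After this replacement $\xi_n(f)$ is a compensated Poisson sum to which each particle contributes $O(n^{-1/2})$. Its variance converges to that of $\sigma(\rho_0)\xi(f)$ by the local central limit theorem. This proves the first claim.

For the second, put $f_r(z)=(-1)^zf(z/n,r/n^2)$. Then $|q*f_r-(1-2\nu)f_r|_2\lesssim n^{-3/2}$, so $|q_j*f_r|_2\lesssim n^{1/2}(|1-2\nu|^j+n^{-2})$. Summing over the two times shows that the variance tends to zero.
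\end{proof}

\section{Renormalization}\label{s:ren}

We treat the walker together with truncated and smoothed versions of it. For $\delta>0$, let $\zeta^\delta$ be the convolution of $\zeta$ with the probability on $\Z^2$ proportional to $\vartheta_\delta(z/n,r/n^2)$. Put $\zeta^0=\zeta$. By Minkowski's inequality, Lemma~\ref{l:mom} holds for $\zeta^\delta$. The covariance of $\zeta^\delta$ at any time lag is still even in space, with $\ell^1$ norm at most one. When $\delta>0$ we assume that $m$ is bounded, and constants may depend on the bound. They never depend on $\delta$, nor on $m$ when $\delta=0$.

For $L\ge1$ let
\[
\chi_r(z)=1\wedge\big(L+1-|z-\mu r|/n\big)_+,\qquad w_r(z)=\eps\chi_r(z)\zeta^\delta(z,r).
\]
The \emph{truncated walker} has transition operators $P+w_r\nabla$, which are Markov because $|\mu+w_r|\le\eps$. It agrees with the \emph{untruncated walker}, for which $\chi\equiv1$, until $|Y|$ exceeds $L$.

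\subsection{General procedure}

For an integer interval $I=[s,t)$ let $|I|=(t-s)/n^2$ be its macroscopic length. We call $I$ \emph{dyadic} if it has the form $[k2^j,(k+1)2^j)$ with $j\ge 0$. Expand the quenched transition operator as
\[
U_I=(P+w_s\nabla)\cdots(P+w_{t-1}\nabla)=P_I+A_I+B_I+R_I,
\]
where $P_I=P^{t-s}$,
\[
A_I=\sum_{r\in I}P^{r-s}w_r\nabla P^{t-r-1},\qquad B_I=\sum_{r<r'\in I}P^{r-s}w_r\nabla P^{r'-r-1}w_{r'}\nabla P^{t-r'-1},
\]
and $R_I$ is the remainder. Let $[h]=n\|\nabla h\|_\infty$. This is the macroscopic Lipschitz constant of $h$ on the parity classes. For an operator $S$ put
\[
\cN_0(S)=\sup_{[h]\le1}\|Sh\|_\infty,\qquad\cN_1(S)=\sup_{[h]\le1}[Sh],\qquad\cN_I(S)=|I|^{-1/2}\cN_0(S)+\cN_1(S).
\]
Then $\cN_I(SS')\le\cN_I(S)\cN_I(S')$. By \eqref{e:hk} there is a constant $C_0$ such that
\begin{equation}\label{e:smooth}
[P_Ih]\le[h],\qquad[P_Ih]\le C_0|I|^{-1/2}\|h\|_\infty.
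\end{equation}

The next statement is deterministic.

\begin{proposition}\label{p:ren}
There are universal constants $\gamma_0\in(0,1/3]$ and $C_1$ such that the following holds. Let $K\ge1$ and write $\gamma_I=K|I|^{1/5}$. Suppose that $I$ is dyadic, that $\gamma_I\le\gamma_0$, and that
\begin{equation}\label{e:K}
\cN_J(A_J)\le\gamma_J,\qquad\cN_J(B_J)\le\gamma_J^2
\end{equation}
for all dyadic $J\subset I$. Then
\[
\cN_0(R_I)\le C_1K^3|I|^{11/10},\qquad\cN_I(U_I-P_I)\le3\gamma_I.
\]
\end{proposition}

\begin{proof}
We show by induction on the length that
\begin{equation}\label{e:ind}
\cN_0(R_I)\le C_1\gamma_I^3|I|^{1/2},\qquad\cN_1(R_I)\le C_2\gamma_I^3.
\end{equation}
We shall take $\gamma_0\le1/(C_1+C_2)$, so that \eqref{e:ind} gives $\cN_I(R_I)\le\gamma_I^2$ and hence both claims.

For a single step, $R_I=0$. Otherwise index the two halves of $I$ by $1$ and $2$. Let $\tau$ be their length, and put $\gamma=K\tau^{1/5}$ and $S_i=A_i+B_i+R_i$. We have
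\[
U_I=U_1U_2,\qquad A_I=A_1P_2+P_1A_2,\qquad B_I=B_1P_2+P_1B_2+A_1A_2.
\]
Therefore
\[
R_I=R_1P_2+P_1R_2+(S_1S_2-A_1A_2).
\]
In the norm of the halves, $A_i$ has size at most $\gamma$ and $B_i+R_i$ at most $2\gamma^2$. The last bracket thus has size at most $8\gamma^3$. Applying the second bound of \eqref{e:smooth} to $P_1R_2$, we get
\[
\cN_0(R_I)\le(2C_1+8)\gamma^3\tau^{1/2},\qquad\cN_1(R_I)\le(C_2+C_0C_1+8)\gamma^3.
\]
The induction closes if $2C_1+8\le2^{11/10}C_1$ and $C_2+C_0C_1+8\le2^{3/5}C_2$. It suffices to take $C_1$ large, and then $C_2$ large.
\end{proof}

\subsection{The first two terms}

For a set $\cD$ of pairs $r<r'$ in $I$, let $B_I^\cD$ be the part of the sum $B_I$ indexed by $\cD$.

\begin{lemma}\label{l:fluct}
Let $I=[s,t)$ with $|I|\le1$, and let $p\ge8$. Suppose that $r'-r\le\theta(t-s)$ for all pairs in $\cD$, where $\theta\le1$. With $M=(L/|I|^{1/2})^{1/p}$,
\[
\|\cN_I(A_I)\|_p\lesssim M|I|^{1/4},\qquad\big\|\cN_I(B_I^\cD-\E B_I^\cD)\big\|_p\lesssim M\theta^{1/4}|I|^{1/2}.
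\]
If the suprema are restricted to starting points $x$ with $|x-\mu s|\ge(L+1+a)n$, where $a\ge0$, both bounds gain a factor $e^{-a}$.
\end{lemma}

\begin{proof}
Put $\ell=t-s$. Fix $x_0$, and let $\Delta$ be its distance from the support of $\chi_s$. We use the weighted norms
\[
|f|_{(r)}^2=\sum_zf(z)^2\exp\big(2|z-x_0-\mu(r-s)|/\sqrt\ell\,\big).
\]
By the Cauchy--Schwarz inequality, $\sum_y|f(y)|\lesssim\ell^{1/4}|f|_{(t)}$.

Let $\beta\in\{0,1\}$, $|x-x_0|\le\sqrt\ell$ and $\phi_r=\chi_r\cdot(\nabla^\beta P^{r-s})(x,\cdot)$. By \eqref{e:hk},
\begin{equation}\label{e:phi}
|\phi_r|_{(r)}\lesssim e^{-\Delta/\sqrt\ell}(1+r-s)^{-1/4-\beta/2}.
\end{equation}
The term of $\nabla^\beta A_Ih(x)$ with index $r$ is $\sum_yf_r(y)\nabla h(y)$, where
\[
f_r(y)=\eps\sum_z\phi_r(z)\zeta^\delta(z,r)P^{t-r-1}(z,y).
\]
Similarly, the term of $\nabla^\beta B_Ih(x)$ with index $(r,r')$ has kernel
\[
f_{r,r'}(y)=\eps^2\sum_{z,z'}\phi_r(z)\,(\nabla P^{r'-r-1})(z,z')\,\chi_{r'}(z')\,P^{t-r'-1}(z',y)\,\zeta^\delta(z,r)\zeta^\delta(z',r').
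\]
Apply Lemma~\ref{l:mom} for each $y$, then Minkowski's inequality and \eqref{e:hk}. This gives
\begin{align*}
\big\|\,|f_r|_{(t)}\big\|_p&\lesssim\eps\,|\phi_r|_{(r)}\,(t-r)^{-1/4},\\
\big\|\,|f_{r,r'}-\E f_{r,r'}|_{(t)}\big\|_p&\lesssim\eps^2\,|\phi_r|_{(r)}\,(r'-r)^{-3/4}(t-r')^{-1/4}.
\end{align*}
After summing over the times, the $\ell^1$ norms of the two kernels are bounded in $L^p$ by constants times
\begin{equation}\label{e:ker}
e^{-\Delta/\sqrt\ell}\,\eps\,\ell^{3/4-\beta/2}\qquad\text{and}\qquad e^{-\Delta/\sqrt\ell}\,\eps^2\theta^{1/4}\ell^{1-\beta/2}.
\end{equation}

Next consider the difference between two such starting points $x,x'$ of equal parity. The bound \eqref{e:phi} gains a factor $1\wedge(|x-x'|/\sqrt{1+r-s})$, which is at most $|x-x'|^{1/4}(1+r-s)^{-1/8}$. The exponent of $1+r-s$ remains above $-1$, so \eqref{e:ker} gains a factor $(|x-x'|/\sqrt\ell)^{1/4}$. By Kolmogorov's chaining argument in $\ell^1$, the bounds \eqref{e:ker} therefore also hold for the supremum over $|x-x_0|\le\sqrt\ell$.

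Finally, sum the $p$-th powers over a grid of points $x_0$ with spacing $\lceil\sqrt\ell\,\rceil$. This produces the factor $M$, and the factor $e^{-a}$ in the restricted case. Since $\eps\ell^{1/4}=|I|^{1/4}$, the lemma follows.
\end{proof}

We turn to the mean of $B_I$. Let $H_j(y)$ be the product of $(\nabla P^{j-1})(0,y)$ and the covariance of $\zeta^\delta$ at $(y,j)$. Put $H_jf(z)=\sum_yH_j(y)f(z+y)$ and $\kappa_j=\sum_yH_j(y)$. Then
\begin{equation}\label{e:EB}
\E B_I=\eps^2\sum_{r\in I}\ \sum_{1\le j<t-r}P^{r-s}\chi_r\,H_j\,\chi_{r+j}P^{t-r-j-1}\nabla.
\end{equation}
The kernel $H_j$ lives on the sites with the parity of $j$. Let $y_j$ be such a site closest to $\mu j$. By \eqref{e:hk},
\begin{equation}\label{e:H}
\sum_y|y-y_j||H_j(y)|\lesssim j^{-1/2},\quad\text{so}\quad H_jf(z)=\kappa_jf(z+y_j)+O\big(j^{-1/2}\|\nabla f\|_\infty\big).
\end{equation}

\begin{lemma}\label{l:mean}
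We have $|\kappa_j|\lesssim|\mu|j^{-1/2}$. If $\delta=0$, then also $|\kappa_j|\lesssim j^{-1}e^{-c\mu^2j}$. In the setting of Lemma~\ref{l:fluct},
\[
\cN_I(\E B_I)\lesssim|I|^{1/2},\qquad\cN_0(\E B_I^\cD)\lesssim(1+|m|)\theta^{1/2}|I|.
\]
\end{lemma}

\begin{proof}
Since the covariance is even, only the even part of $(\nabla P^{j-1})(0,\cdot)$ contributes to $\kappa_j$. Its Fourier transform is $-\sin\omega\;\mathrm{Im}\,(\cos\omega+i\mu\sin\omega)^{j-1}$, which has modulus at most $Cj|\mu|\sin^2\omega\;e^{-cj\sin^2\omega}$. Integrating over $\omega$ gives the first bound. The second follows from \eqref{e:hk} and $C_j\le q_j$.

Consequently $\sum_{j\le n^2}|\kappa_j|\lesssim1$. For $\delta=0$, split the sum at $j=\mu^{-2}$. For $\delta>0$, use that $m=n\mu$ is bounded.

If $[h]\le1$, then $f=\chi_{r+j}P^{t-r-j-1}\nabla h$ satisfies $\|f\|_\infty\le1/n$ and $\|\nabla f\|_\infty\lesssim(t-r-j)^{-1/2}/n$. By \eqref{e:H},
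\[
n\|H_jf\|_\infty\lesssim|\kappa_j|+j^{-1/2}(t-r-j)^{-1/2}.
\]
The sum of the right side over $j$ is bounded. Inserting this in \eqref{e:EB}, and using \eqref{e:hk} for the gradient, gives the bound on $\cN_I(\E B_I)$. With $\ell=t-s$, the sum over $r\in I$ and $j\le\theta\ell$ is at most $C\ell\,\theta^{1/2}(1+|\mu|\sqrt\ell)$. This gives the last bound.
\end{proof}

\subsection{Bounds on the displacement}

Given $T,L\ge1$, let $K\ge1$ be the smallest number such that \eqref{e:K} holds for all dyadic $J\subset[0,(T+1)n^2]$ with $|J|\le1$. There are $O(T/\tau)$ such intervals of length $\tau$. For $p>30$, Lemmas~\ref{l:fluct} and~\ref{l:mean} give
\begin{equation}\label{e:EK}
\E[K^p]\lesssim1+\sum_{\tau}\frac T\tau\,\frac L{\sqrt\tau}\,\tau^{p/20}\lesssim LT,
\end{equation}
where $\tau\le1$ runs over the dyadic lengths.

\begin{proposition}\label{p:disp}
Let $T\ge1$, $p\ge1$, $\eta>0$ and $0\le s\le t\le T$. The truncated walker satisfies
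\begin{equation}\label{e:quenched}
\E\Big[\sup_{s\le u\le t}|Y_u-Y_s|^p\,\Big|\,N\Big]^{1/p}\lesssim\sqrt{t-s}+K^{5/2}(t-s).
\end{equation}
The untruncated walker satisfies
\begin{equation}\label{e:annealed}
\P\Big(\sup_{u\le T}|Y_u|>L\Big)\lesssim L^{-p}\ \text{ for }L\ge T^2,\qquad\|Y_t-Y_s\|_p\lesssim T^\eta(1+t-s).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau_0=(\gamma_0/K)^5$. For a dyadic $I$ with $|I|\le\tau_0$, apply Proposition~\ref{p:ren} to $h(y)=|y-x-\mu n^2|I||/n$. It shows that the increment of $Y$ over $I$ has quenched absolute mean at most $2|I|^{1/2}$, from every starting point $x$. Any integer interval is a union of dyadic ones, with at most two of each length. So the same bound holds, up to a constant, for every interval of length at most $\tau_0$.

Suppose that $t-s\le\tau_0$. By the Markov property and Ottaviani's inequality, the supremum in \eqref{e:quenched} exceeds $C\sqrt{t-s}$ with quenched probability at most $1/2$. The same holds from any starting point and any starting time in $[s,t]$. Iterating gives exponential tails, and hence \eqref{e:quenched}. For longer intervals, use the triangle inequality. (Times below $n^{-2}$ are covered by the deterministic bound $|Y_t-Y_s|\le2n(t-s)$.)

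By \eqref{e:EK} and \eqref{e:quenched}, the truncated walker leaves $[-L,L]$ before time $T$ with probability at most $CLT(T/L)^p$, for every large $p$. This gives the first part of \eqref{e:annealed}. For the second take $L=T^2$. Then $\|K^{5/2}\|_p\lesssim T^\eta$ by \eqref{e:EK} and Jensen's inequality. The event that the two walkers differ is handled by the first part and the Cauchy--Schwarz inequality.
\end{proof}

\section{Scaling limit: proof of Theorem~\ref{t:limit}}\label{s:lim}

In this section $\rho\to\rho_0$ and $m\to m_0$. Objects built from $\zeta^\delta$ carry a superscript $\delta$, and those without it refer to $\delta=0$. We call a family of random variables \emph{negligible} if it tends to zero in probability when first $\eps\to0$ and then $\delta\to0$.

\subsection{Comparison with a smooth drift}

We shall twice use the following decomposition. Cut a dyadic interval $I$ into $1/\theta$ dyadic pieces $I_1,I_2,\dots$ of equal length. Let $\cD$ consist of the pairs of times lying in the same piece or in adjacent pieces. Then
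\begin{equation}\label{e:split}
B_I=B_I^\cD+\sum_{k\ge i+2}P^{\cdot}A_{I_i}P^{\cdot}A_{I_k}P^{\cdot},
\end{equation}
where the powers of $P$ fill the remaining times. The middle power spans at least one piece.

\begin{lemma}\label{l:comp}
Fix $T,L\ge1$ and $\tau>0$. The maximum of $\cN_0(A_I-A_I^\delta)+\cN_0(B_I-B_I^\delta)$ over dyadic $I\subset[0,(T+1)n^2]$ with $\tau\le|I|\le1$ is negligible.
\end{lemma}

\begin{proof}
The number of intervals is bounded, so we consider one, $I=[s,t)$. We have $A_Ih(x)=\sum_ya(x,y)\nabla h(y)$, where
\[
a(x,y)=n^{-5/2}\sum_{r\in I}\sum_zf_n(z,r)\zeta(z,r),\qquad f_n(z,r)=n^2P^{r-s}(x,z)\chi_r(z)P^{t-r-1}(z,y).
\]
We must bound the supremum over $x$ of $n^{-1}\sum_y|a(x,y)-a^\delta(x,y)|$. This function of $x$ is $(K+K^\delta)$-Lipschitz in macroscopic units on each parity class. It is small for large $|x|/n$ by Lemma~\ref{l:fluct}. It therefore suffices to bound its expectation, uniformly for $x/n$ in a bounded set.

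Regard $f_n$ as a step function of $(z/n,r/n^2)$, and let $\cB=L^1(dt;L^2(dx))$. By Lemma~\ref{l:mom}, any sum of the above form, with $\zeta$ or $\zeta^\delta$, has $L^2(\P)$ norm at most $C\|f_n\|_\cB$. By \eqref{e:hk}, $\|f_n\|_\cB\le C(\tau)e^{-c(y-x)^2/n^2}$. So we may also take $y/n$ bounded.

Pass to a subsequence along which $x/n$, $y/n$, $s/n^2$, $t/n^2$ converge and the parities of $x,y,s,t$ are constant. Then either $f_n=0$, or the local central limit theorem and \eqref{e:hk} give
\[
\big\|f_n-2\big(1\pm(-1)^{z+r}\big)f\big\|_\cB\to0,
\]
where $f$ is the product of two Gaussian kernels and the limiting cutoff. Approximate $f$ in $\cB$ by smooth, compactly supported functions. Lemma~\ref{l:clt} shows that the alternating part contributes nothing to $a$ in the limit. The same is true for $a^\delta$, as $\zeta^\delta$ is an average of translates of $\zeta$. Hence
\[
\limsup_{\eps\to0}\|a(x,y)-a^\delta(x,y)\|_2\lesssim\|f-f*\vartheta_\delta(-\cdot)\|_\cB.
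\]
The possible functions $f$ form a compact subset of $\cB$, so the right side tends to zero uniformly as $\delta\to0$. This proves the claim for $A_I$.

For $B_I$, use \eqref{e:split}. By Lemmas~\ref{l:fluct} and~\ref{l:mean}, $\E\,\cN_0(B_I^\cD)\le C(L,\tau)\theta^{1/4}$, uniformly in $\delta\ge0$. By \eqref{e:smooth}, each other term differs from its smoothed version, in the norm $\cN_0$, by at most
\[
K\,\cN_0(A_{I_i}-A_{I_i}^\delta)+C_0K^\delta(\theta\tau)^{-1/2}\,\cN_0(A_{I_k}-A_{I_k}^\delta).
\]
For fixed $\theta$ this is negligible by the first part. Now let $\theta\to0$.
\end{proof}

Let $\Q_\eps^\delta$ be the quenched law of $(X_{n^2t}/n)_{t\ge0}$ for the untruncated walker built from $\zeta^\delta$, and write $\Q_\eps=\Q^0_\eps$. Let $d_T$ be the bounded Lipschitz distance between the laws induced on $C[0,T]$.

\begin{proposition}\label{p:comp}
For every $T\ge1$, $d_T(\Q_\eps,\Q_\eps^\delta)$ is negligible.
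\end{proposition}

\begin{proof}
By \eqref{e:annealed} we may consider the truncated walkers, with $L$ large and fixed. By \eqref{e:EK} we may work on the event $K\vee K^\delta\le K_0$, with $K_0$ large and fixed.

Take a grid of dyadic intervals with mesh in $(\tau_1/2,\tau_1]$, where $K_0\tau_1^{1/5}\le\gamma_0$. By \eqref{e:quenched} and Kolmogorov's criterion, replacing both paths by their linear interpolations on this grid changes $d_T$ by an amount that vanishes with $\tau_1$. This is uniform in $\eps$ and $\delta$.

Consider a Lipschitz function of the positions at the grid times, and integrate out these positions from last to first. Since $\cN_1(U_I^\delta)\le2$, each step multiplies the Lipschitz constants in the remaining variables by at most $3$. The two quenched expectations thus differ by at most $C(T,\tau_1)\max_I\cN_0(U_I-U_I^\delta)$, where $I$ runs over the grid intervals.

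Cut such an $I$ into dyadic intervals $J_1,\dots,J_k$ of equal length in $(\tau/2,\tau]$. Then
\[
U_I-U_I^\delta=\sum_{i\le k}U_{J_1}\cdots U_{J_{i-1}}\,(U_{J_i}-U_{J_i}^\delta)\,U^\delta_{J_{i+1}\cup\dots\cup J_k}.
\]
The last index set is a union of dyadic intervals of distinct lengths. By Proposition~\ref{p:ren}, the $\cN_1$ norm of its operator is at most a product of factors $1+3\gamma_J$ over distinct dyadic lengths, which is bounded. The same proposition now gives
\[
\cN_0(U_I-U_I^\delta)\lesssim K_0^3\tau^{1/10}+\tau^{-1}\max_i\big(\cN_0(A_{J_i}-A_{J_i}^\delta)+\cN_0(B_{J_i}-B_{J_i}^\delta)\big).
\]
Apply Lemma~\ref{l:comp}, let $\tau\to0$, and then let $\tau_1\to0$.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{t:limit}(i) and (ii)]
Fix $\delta>0$. At the point $(x,t)=(z/n,r/n^2)$, the macroscopic drift of the smoothed walker is
\[
m+\sqrt n\,\zeta^\delta(z,r)=m+(1+o(1))\,\xi_n\big(\vartheta_\delta(x-\cdot,t-\cdot)\big),
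\]
where the $o(1)$ is a deterministic constant. By Lemma~\ref{l:mom}, all derivatives of the right side in $(x,t)$ are bounded in $L^2(\P)$. By Sobolev's inequality and Lemma~\ref{l:clt}, the drift therefore converges in distribution, locally uniformly, to $m_0+\sigma\xi*\vartheta_\delta$. This limit is smooth and grows sublinearly, so the corresponding equation is well posed and does not explode.

Skorohod's representation and the classical diffusion approximation for Markov chains \cite[Section 11.2]{SV} show that $\Q_\eps^\delta\to\Q^\delta$ in distribution. The convergence is joint for any two choices of $(\delta,\vartheta)$. Hence
\[
\E\,d_T(\Q^\delta,\Q^{\delta'})=\lim_{\eps\to0}\E\,d_T(\Q_\eps^\delta,\Q_\eps^{\delta'}).
\]
By Proposition~\ref{p:comp}, this tends to zero as $\delta,\delta'\to0$, even if the two mollifiers differ. Completeness gives (i). A second use of Proposition~\ref{p:comp} gives (ii).
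\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:limit}(iii)]
The law of $Z$ depends only on $(m_0,\sigma,\nu)$, and the claim is trivial if $\sigma=0$. If $\sigma>0$, then $\bar b'(\rho_0)\ne0$, so we can arrange $m=m_0$ for every small $\eps$. Fix a small $t$, and let $\eps\to0$ along values for which $\ell=n^2t$ is a power of two. Take $T=L=1$, $I=[0,\ell)$, $\omega=\lambda/\sqrt\ell$ and $h(x)=e^{i\omega(x-\mu\ell)}$. Constants may depend on $\lambda$, so $[h]\lesssim t^{-1/2}$.

By \eqref{e:quenched}, truncation changes $\E h(X_\ell)$ by $O(t)$. We have $\E A_I=0$ and $P_Ih(0)\to e^{-\lambda^2/2}$. On the event $\gamma_I\le\gamma_0$, Proposition~\ref{p:ren} gives $|R_Ih|\lesssim K^3t^{3/5}$. The complement has probability $O(t^p)$ for all $p$, and on it $|R_Ih|\lesssim K^2$ by \eqref{e:K}. Thus $\E|R_Ih(0)|\lesssim t^{3/5}$.

It remains to compute $\E B_Ih(0)$ from \eqref{e:EB}. The function $f=P^{\ell-r-j-1}\nabla h$ is a plane wave of modulus $O(\ell^{-1/2})$. By \eqref{e:H},
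\[
H_j(\chi_{r+j}f)(z)=\chi_{r+j}(z+y_j)H_jf(z)+O\big(j^{-1/2}n^{-1}\ell^{-1/2}\big),
\]
and the errors contribute $O(t)$ in total. Moreover $\sum_j\|H_jf\|_\infty\lesssim\ell^{-1/2}$, and the remaining cutoffs equal one outside a set of $P^r(0,\cdot)$-probability $O(t)$. Therefore
\[
\E B_Ih(0)=\eps^2e^{-i\omega\mu\ell}\,i\sin\omega\sum_{j<\ell}(\ell-j)(\cos\omega+i\mu\sin\omega)^{\ell-j-1}\sum_yH_j(y)e^{i\omega y}+O(t).
\]
By \eqref{e:H} and Lemma~\ref{l:mean}, $\ell\,|\sum_yH_j(y)e^{i\omega y}|\lesssim(j/\ell)^{-1/2}$. Suppose $j/\ell\to r>0$, and put $a=m_0\sqrt t$. Lemma~\ref{l:cov} and the local central limit theorem give
\[
\ell\sum_yH_j(y)e^{i\omega y}\to\sigma^2\int\frac{y-ar}{r}\,g_r(y-ar)\,g_{\nu r}(y)\,e^{i\lambda y}\,dy.
\]
As $t\to0$, the right side tends to
\[
\frac{i\lambda\sigma^2\nu}{\sqrt{2\pi(1+\nu)^3r}}\exp\Big(-\frac{\lambda^2\nu r}{2(1+\nu)}\Big).
\]
Since $\eps^2\sqrt\ell=\sqrt t$, dominated convergence yields the stated expansion.

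A Gaussian characteristic function $\varphi$ satisfies $|\varphi(2)|=|\varphi(1)|^4$. Our expansion violates this at order $\sqrt t$, because the integral in it is strictly increasing in $\lambda^2$.
\end{proof}

\begin{remark}\label{r:sep}
Theorem~\ref{t:limit} also holds if $N$ is the stationary symmetric exclusion process with swap rate $\nu/2$ per edge, observed at integer times. Here $\rho_0\in(0,1)$ and $\sigma^2=\rho_0(1-\rho_0)(b(1)-b(0))^2$. For bounded $m$, the medium entered the proof only through Lemmas~\ref{l:cov}--\ref{l:clt} and the local central limit theorem for $q_j$. For exclusion, $C_j$ is exactly $\sigma(\rho)^2q_j$, with $q_j$ the continuous-time kernel. The bound on $\xi'_n$ follows as before, and the convergence of $\xi_n$ is the equilibrium fluctuation theorem \cite[Chapter 11]{KL}.

For Lemma~\ref{l:mom}, let $\pi$ be the stirring permutation between times $r$ and $r'$. Given $\pi$, the variable $S$ is a quadratic form in independent, centred, bounded variables. So $\|S-\E[S|\pi]\|_p\lesssim|F|_2$. Next, $\E[S|\pi]$ is a multiple of $\sum_zF(z,\pi(z))$. Its Doob martingale in time is $\sum_zF_u(z,\pi_u(z))$, where $F_u$ solves the backward heat equation in its second variable. The jumps are $O(|F|_2)$. The predictable quadratic variation is at most $C\int\sum_{z,y}|F_u(z,y+1)-F_u(z,y)|^2\,du\lesssim|F|_2^2$. The Burkholder--Rosenthal inequality again gives the required bound.
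\end{remark}

\section{The speed: proof of Theorem~\ref{t:speed}}\label{s:speed}

Now $b$ is non-decreasing and $\delta=0$. Put $\psi(\rho,t)=\E^\rho[Y_t]/t$, where $Y$ is centred using the density $\rho$. Then $\underline v/\eps^2$ and $\overline v/\eps^2$ are the lower and upper limits of $m+\psi(\rho,t)$ as $t\to\infty$. Note that $m+\psi(\rho,t)$ is non-decreasing in $\rho$, and that changing $\rho$ by $a\eps$ changes $m$ by $O(a)$. We omit integer parts of lattice times, which affect $Y$ by $O(1/n)$.

\subsection{From one scale to all larger scales}

\begin{proposition}\label{p:sub}
There is a constant $T_0$ such that, if $T\ge T_0$, $|m|\le T^{100}$ and $t\ge T^2$, then
\[
\psi(\rho-2\eps T^{-1/10},T)-CT^{-1/10}\le\psi(\rho,t)\le\psi(\rho+2\eps T^{-1/10},T)+CT^{-1/10}.
\]
\end{proposition}

\begin{proof}
We prove the upper bound; the lower bound is symmetric. First let $|m|\le T^{200}$ and $t\in[T^2,T^4]$, and put $\rho'=\rho+\eps T^{-1/10}$. For $s\le T^4$, Lemma~\ref{l:dec}, the Cauchy--Schwarz inequality and \eqref{e:annealed} give
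\[
\E^\rho\big[Y_{s+\sqrt T+T}-Y_s\big]\le T\psi(\rho',T)+CT^{9/10}.
\]
Sum this over $k=\lfloor t/(T+\sqrt T)\rfloor$ consecutive intervals. By \eqref{e:annealed}, the leftover interval contributes $O(T^{1+\eta})$, and $|\psi(\rho',T)|\lesssim T^\eta$. Since $kT/t=1-O(T^{-1/2})$, we obtain
\begin{equation}\label{e:onestep}
\psi(\rho,t)\le\psi(\rho+\eps T^{-1/10},T)+CT^{-1/10}.
\end{equation}

For general $t\ge T^2$, choose $i\ge0$ such that $t$ lies between the square and the fourth power of $T^{2^i}$. Apply \eqref{e:onestep} successively at the scales $T^{2^i},\dots,T^2,T$. If $T_0$ is large, the total increase of the density is at most $2\eps T^{-1/10}$ and the total error is $O(T^{-1/10})$. Monotonicity in $\rho$ completes the proof.
\end{proof}

\subsection{Large drift}

\begin{lemma}\label{l:large}
Let $\eps\to0$, $\rho\to\rho_0$, $m\to\pm\infty$ and $T^{100}/|m|\to1$. Then $\psi(\rho,T)\to\mp\sigma(\rho_0)^2/(1+\nu)$.
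\end{lemma}

\begin{proof}
By Proposition~\ref{p:disp} we may use the truncated walker with $L=2T^2$. Since $|m|\le\sqrt n$, all the scales below are much larger than the lattice spacing.

Partition $[0,Tn^2)$ into dyadic intervals $I=[s,t)$ of length $\tau\in(1/(2T),1/T]$, and a leftover piece whose contribution to $\psi$ vanishes. With $h(x)=x/n$, the mean increment of $Y$ over $I$ is
\[
\E\big[(A_I+B_I+R_I)h(X_s)\big].
\]
We show that this equals $\tau\big(\sum_j\kappa_j+o(1)\big)$, uniformly in $I$. The event that $K>T^{1/100}$ or $|X_s-\mu s|>nT^2$ has probability $O(T^{-p})$ for all $p$. By \eqref{e:quenched} it can be discarded. Off this event, Proposition~\ref{p:ren} gives $\|R_Ih\|_\infty=o(\tau)$.

\emph{The first term.} Let $J=[s',t')$ be any dyadic subinterval of $I$. Since $0\le C_j\le q_j$, the bounds \eqref{e:hk} give, for every $x$,
\[
\E\big[(A_Jh(x))^2\big]\lesssim n^{-3}\sum_{r\le r'\in J}(1+r'-s')^{-1/2}\,e^{-c\mu^2(r'-r)^2/n^2}\lesssim\frac1{|m|}.
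\]
On each parity class of $\{|x-\mu s'|\le4T^2n\}$, take a net of mesh $nT^{-10}$. It has $O(T^{12})$ points. Between these points use $[A_Jh]\le K$, and outside the region use Lemma~\ref{l:fluct}. This yields
\begin{equation}\label{e:Asmall}
\big\|\,\|A_Jh\|_\infty\big\|_2\lesssim T^{-9}.
\end{equation}

\emph{Fluctuations of the second term.} Use \eqref{e:split} with $\theta\in(1/(2T),1/T]$. By Lemma~\ref{l:fluct},
\[
\E\big\|(B_I^\cD-\E B_I^\cD)h\big\|_\infty\lesssim T^\eta\theta^{1/4}\tau=o(\tau).
\]
There are $O(T^2)$ other terms. Since $\nabla Ph=\nabla h$, \eqref{e:smooth} bounds each by $CKT\|A_{I_k}h\|_\infty$. With \eqref{e:Asmall}, we conclude that $\E\|(B_I-\E B_I)h\|_\infty=o(\tau)$.

\emph{Mean of the second term.} By \eqref{e:EB} and \eqref{e:H},
\[
\E B_Ih(x)=n^{-2}\sum_{r\in I}\ \sum_{j<t-r}\kappa_j\,P^{r-s}\big(\chi_r\,\chi_{r+j}(\cdot+y_j)\big)(x)+O(\tau^{3/2}).
\]
For $|x-\mu s|\le nT^2$, the factor multiplying $\kappa_j$ is $1-o(1)$. By Lemma~\ref{l:mean}, $\sum_j|\kappa_j|\lesssim1$. The restriction $j<t-r$ can be dropped, because $\mu^2n^2\tau=m^2\tau\to\infty$. So $\E B_Ih(x)=\tau\big(\sum_j\kappa_j+o(1)\big)$, as claimed.

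It remains to evaluate $\sum_j\kappa_j$. Write $\sigma=\sigma(\rho_0)$. We have $\mu\to0$. If $\mu^2j\to r>0$, then Lemma~\ref{l:cov} and the local central limit theorem give
\[
\mu^{-2}\kappa_j\to\sigma^2g'_{(1+\nu)r}(\pm r)=\mp\frac{\sigma^2}{1+\nu}\,g_{(1+\nu)r}(r).
\]
Lemma~\ref{l:mean} provides an integrable bound, and $\int_0^\infty g_{(1+\nu)r}(r)\,dr=1$. Hence $\sum_j\kappa_j\to\mp\sigma^2/(1+\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:speed}]
For (i), apply Proposition~\ref{p:sub} with $T=|m|^{1/100}$, and Lemma~\ref{l:large} at the densities $\rho\pm2\eps T^{-1/10}$.

For (ii), note that $\bar b'>0$, so every $x\in\R$ is the limit of $m$ along some $\rho_\eps\to\rho_0$. Let $\varphi(x,t)=\E[Z_t]/t$ for the process with $m_0=x$. By Theorem~\ref{t:limit} and \eqref{e:annealed}, $m+\psi(\rho,t)\to\varphi(x,t)$ when $m\to x$. Hence $\varphi$ is non-decreasing in $x$. It is odd in $x$, because $-\xi(-\cdot,\cdot)$ has the law of $\xi$.

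Let $\underline\varphi(x)$ and $\overline\varphi(x)$ be the lower and upper limits of $\varphi(x,t)$ as $t\to\infty$. In Proposition~\ref{p:sub}, let $\eps\to0$, then $t\to\infty$, then $T\to\infty$. We find that these limits are finite and that
\[
\overline\varphi(x)\le\underline\varphi(x')\qquad\text{whenever }x<x'.
\]
So $\fv=(\underline\varphi+\overline\varphi)/2$ is odd and non-decreasing, and $\underline\varphi=\overline\varphi=\fv$ at its points of continuity.

Now let $m\to m_0$, and in Proposition~\ref{p:sub} let first $t\to\infty$, then $\eps\to0$, then $T\to\infty$. For $x<m_0<x'$ we obtain
\[
\fv(x)\le\liminf_{\eps\to0}\frac{\underline v}{\eps^2}\le\limsup_{\eps\to0}\frac{\overline v}{\eps^2}\le\fv(x').
\]
This proves the convergence at points of continuity.

Finally, take any sequence of continuity points $x_k\to\pm\infty$. Choose $\eps_k\to0$ and $\rho_k\to\rho_0$ with $m=x_k$ and $|\overline v/\eps_k^2-\fv(x_k)|\le1/k$. Part (i) gives $\fv(x_k)-x_k\to\mp\sigma^2/(1+\nu)$. By monotonicity, the same holds along every sequence tending to $\pm\infty$.
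\end{proof}

\appendix
\section{Decoupling inside the window}\label{s:dec}

We use the soft local times of Popov and Teixeira \cite[Section 4]{PT} in the following form. Let $\Pi$ be a Poisson process of unit intensity on $\Z\times\R_+$, and let $f_1,f_2,\dots$ be probability laws on $\Z$. From $\Pi$ one can build independent variables $\mathsf Z_i$ with laws $f_i$, and i.i.d.\ mean one exponential variables $E_i$. For each $k$, the points $\mathsf Z_1,\dots,\mathsf Z_k$ are exactly the projections of the points of $\Pi$ on or below the graph of $\sum_{i\le k}E_if_i$. If each site is in the support of only finitely many $f_i$, this extends to $k=\infty$.

\begin{lemma}\label{l:dec}
Let $b$ be non-decreasing, $T\ge T_0$, $|m|\le T^{200}$ and $0\le s\le T^4$. The process $Y$ at density $\rho$ can be coupled with the process $Y'$ at density $\rho'=\rho+\eps T^{-1/10}$ so that
\[
Y_{s+\sqrt T+T}-Y_s\le Y'_T+CT^{9/10}
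\]
with probability $1-O(T^{-100})$. For $\rho'=\rho-\eps T^{-1/10}$, the same holds for the inequality $Y_{s+\sqrt T+T}-Y_s\ge Y'_T-CT^{9/10}$.
\end{lemma}

\begin{proof}
Put $r=n^2s$, $j=n^2\sqrt T$, $\Lambda=T^{210}$ and
\[
e(y)=\eps T^{-1/10}\max\big(1,|y|/(n\Lambda)\big).
\]
Condition on the medium and the walker up to time $r$. Generate the positions of the particles at time $r+j$ by soft local times, from a process $\Pi$ independent of this history. Attach an independent future trajectory to every point of $\Pi$, and fill in the times between $r$ and $r+j$ by bridges. The particles are then the points below the graph of
\[
G(y)=\sum_xq_j(y-x)\Gamma_x,
\]
where $\Gamma_x$ is a sum of $N(x,r)$ exponential variables.

\emph{Domination.} Without the conditioning, the $\Gamma_x$ are i.i.d., with mean $\rho$ and all moments finite. Hence $\|G(y)-\rho\|_p\lesssim j^{-1/4}$ and $\|G(y+1)-G(y)\|_p\lesssim j^{-3/4}$. The maximum of $|G-\rho|$ over an interval of length $\sqrt j$ therefore has $L^p$ norm $O(j^{-1/4})=O(\eps T^{-1/8})$. A union bound over such intervals gives
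\[
\P\big(|G(y)-\rho|>e(y)\text{ for some }y\big)\lesssim\Lambda T^{-p/40}.
\]
Off this event, the medium from time $r+j$ on is contained in the system $N^+$ formed by the points of $\Pi$ below $\rho+e$.

Let $x_0$ be the first site at or above $X_r+\mu j+nT^{3/5}$ with the parity of $r+j$. By \eqref{e:annealed}, $X_{r+j}\le x_0$ except with probability $O(T^{-p})$. Start a walker $X^+$ in $N^+$ from $(x_0,r+j)$, using the same uniform variables as $X$. Off the two exceptional events, $X\le X^+$ from then on. Note that $x_0$ is independent of $N^+$ and of these uniform variables.

\emph{Return to a constant density.} The initial intensity of $N^+$ equals $\rho'$ on $|y|\le n\Lambda$. Keep only the trajectories that visit $[-n\Lambda/2,n\Lambda/2]$ within the next $n^2T$ steps, and compare them with those of a system of constant density $\rho'$. The squared total variation distance between two Poisson processes is bounded by a constant times the squared Hellinger distance between their intensities. Here this is at most
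\[
C\sum_{|y|>n\Lambda}e(y)^2\,e^{-cy^2/(n^2T)}\lesssim e^{-T},
\]
where we used $\eps^2=1/n$.

By \eqref{e:annealed} and $|m|\le T^{200}$, a walker started from $x_0$ in the system of constant density stays in $[-n\Lambda/2,n\Lambda/2]$ for $n^2T$ steps, except with probability $O(T^{-p})$. So $X^+-x_0$ can be coupled to agree, during these steps, with a walker at density $\rho'$. Write $m'=\bar b(\rho')/\eps$. Outside an event of probability $O(T^{-100})$,
\[
Y_{s+\sqrt T+T}-Y_s\le T^{3/5}+2/n+(m'-m)T+Y'_T.
\]
Since $m'-m=O(T^{-1/10})$, this is the first claim. For the second, use the points of $\Pi$ below $(\rho-e)_+$ and start the auxiliary walker at or below $X_r+\mu j-nT^{3/5}$.
\end{proof}

\end{document}
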